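# The sharp deleted product criterion for compacta, and a solution of Borsuk's problem on absolute retracts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact metric space of dimension at most $n$, and let $2m\ge 3n+3$. We prove that the Gauss map, from the space of embeddings $X\to\mathbb R^m$ to the space of equivariant maps $X\times X\setminus\Delta\to S^{m-1}$, is $(2m-3n-3)$-connected. This extends the Melikhov–Shchepin embeddability criterion to the optimal range, and classifies embeddings up to isotopy when $2m\ge 3n+4$. We also give an exact formula for the distance from a map to the set of embeddings. Finally, for every $n\ge2$ we construct an $n$-dimensional compact absolute retract that does not embed in $\mathbb R^{2n}$.

## 1. Introduction

A *compactum* is a nonempty compact metric space, and all maps are continuous. We use the maximum norm $|\cdot|$ on $\mathbb R^m$, with unit sphere $S^{m-1}$.

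Put $\tilde X=X^2\setminus\Delta$. Let $\operatorname{Eq}(X,m)$ be the space of maps $\Phi:\tilde X\to S^{m-1}$ with $\Phi(y,x)=-\Phi(x,y)$, in the compact-open topology. Let $\operatorname{Emb}(X,m)$ be the space of topological embeddings $X\to\mathbb R^m$, with the uniform metric. For a map $g$ on $X$ write
$$\delta g(x,y)=g(x)-g(y).$$
The *Gauss map* $\operatorname{Emb}(X,m)\to\operatorname{Eq}(X,m)$ sends $g$ to $\delta g/|\delta g|$.

### Known results

For smooth $n$-manifolds (Haefliger [Ha]) and $n$-polyhedra (Weber [We]), every equivariant homotopy class is realized by an embedding if $2m\ge3n+3$. The embedding is unique up to isotopy if $2m\ge 3n+4$. Dax [Da] treated higher homotopy groups in the smooth case. Criteria for approximating maps of polyhedra by embeddings are due to Repovš–Skopenkov [RS] and Melikhov [Me].

For arbitrary compacta, the best criterion I know is the main theorem of Melikhov and Shchepin [MS]:

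> If $\dim X=n$ and $2m\ge 3n+4$, then $X$ embeds in $\mathbb R^m$ if and only if $\operatorname{Eq}(X,m)\neq\emptyset$.

For $2m=3n+3$ they obtain only a criterion for quasi-embeddability, that is, for maps with arbitrarily small point-inverses. They ask whether the embeddability criterion holds for $3$-dimensional compacta in $\mathbb R^6$ [MS, Problem 2.5].

Their motivation was Borsuk's problem of 1959: does every $n$-dimensional compact absolute retract (AR) embed in $\mathbb R^{2n}$? See [Bo, IX.2.4] and [MS, Problem 1.1]. The answer is yes for $n=1$. Non-embeddable contractible compacta and non-embeddable ANRs are known, but [MS] leaves the problem open, and I know of no later solution.

### New results

A map is *$c$-connected* if it is bijective on $\pi_i$ for $i<c$ and surjective on $\pi_c$, for all base points. An *isotopy* is a path of embeddings. It is not required to be ambient.

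**Theorem A.** *Let $X$ be a compactum with $\dim X\le n$, and let $2m\ge3n+3$. Then the Gauss map $\operatorname{Emb}(X,m)\to \operatorname{Eq}(X,m)$ is $(2m-3n-3)$-connected. In particular:*

1. *Every equivariant map $\tilde X\to S^{m-1}$ is equivariantly homotopic to the Gauss map of an embedding.*
2. *If $2m\ge3n+4$, isotopy classes of embeddings $X\to\mathbb R^m$ correspond bijectively to equivariant homotopy classes of maps $\tilde X\to S^{m-1}$.*

The range in (1) is optimal. Whenever $m\ge\max(4,n)$ and $2m<3n+3$, the embeddability criterion fails already for some $n$-polyhedron [SS, FKT, SSS]. The case $(n,m)=(3,6)$ answers [MS, Problem 2.5] affirmatively; see §4.

Call a map $G:X^2\to\mathbb R^m$ *skew* if $G(y,x)=-G(x,y)$, and *isovariant* if in addition it vanishes only on $\Delta$. Let $\operatorname{Iso}(X,m)$ be the space of isovariant maps, with the uniform metric.

**Theorem B.** *Under the hypotheses of Theorem A, every map $g:X\to\mathbb R^m$ satisfies*
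$$\operatorname{dist}\big(g,\operatorname{Emb}(X,m)\big)=\tfrac12\operatorname{dist}\big(\delta g,\operatorname{Iso}(X,m)\big).$$
*In particular, $g$ is a uniform limit of embeddings if and only if $\delta g$ is a uniform limit of isovariant maps.*

**Theorem C.** *For every $n\ge2$ there is an $n$-dimensional compact AR $X$ with $\operatorname{Eq}(X,2n)=\emptyset$. Hence $X$ does not embed in $\mathbb R^{2n}$.*

This answers Borsuk's problem negatively for all $n\ge2$. The example is the one-point compactification of a mapping telescope of $(n-1)$-polyhedra, so it also answers [MS, Problem 1.5].

### Methods and credit

The proofs do not use the embedding theorems of [Ha], [We] or [MS].

For Theorems A and B we replace the coordinates of an isovariant map, one at a time, by functions of the form $\delta u$. This idea is the Gromov–Eliashberg removal of singularities [GE], which gives a proof of Haefliger's smooth theorem [Sz]. For compacta there is a further difficulty: isovariance is not an open condition, so general position perturbations can destroy it. We keep track of the resulting error and remove it by a pinching construction (Lemma 6) and a limit process.

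Theorem C is proved independently in §5. Forcing an odd linking invariant in a telescope to be divisible by every power of $3$ is a strategy from [MS, §1 and Example 2.12]. What is new is a telescope for which it works.

## 2. The parametric theorem and three tools

In §§2–3 we fix a compactum $(X,d)$ with $\dim X\le n$, and an integer $k\ge0$ with
$$3n+k\le 2m-3.\tag{1}$$
This implies $n\le m-2$. Put
$$B=\mathbb R^k,\qquad Y=X\times B,\qquad M=X^2\times B.$$
We regard maps on $Y$ and $M$ as families over $B$, and apply $\delta$, "skew" and "isovariant" fibrewise. The symbol $\Delta$ now denotes the fibrewise diagonal in $M$. "Symmetric" means invariant under exchanging the two copies of $X$.

We usually suppress the parameter $b\in B$: all points in one formula lie over the same $b$. A *gauge* is a map $B\to(0,\infty)$. For a map $h$ on $Y$ or $M$, let $\|h\|$ be the fibrewise maximum of $|h|$, which is a continuous function on $B$. When $k=0$, gauges are just positive numbers.

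**Theorem 1.** *Let $g:Y\to\mathbb R^m$ be a map, $G:M\to\mathbb R^m$ an isovariant map, and $\varepsilon$ a gauge with $\|G-\delta g\|<2\varepsilon$. Then there is a fibrewise injective map $f:Y\to\mathbb R^m$ with $\|f-g\|<\varepsilon$. Moreover, there is a homotopy of isovariant maps $G_t$ from $G$ to $\delta f$ with $\|G_t-\delta g\|<2\varepsilon$.*

We repeatedly use the following consequence of compactness and partitions of unity on $B$.

**(P)** On a metric space with a proper map to $B$, such as a closed subset of $M$, every positive continuous function is bounded below by a gauge.

For skew maps $F,G:M\to\mathbb R^m$ and $1\le j\le m$, define
$$Z(F,G)=\{p\in M: 0\in[F(p),G(p)]\},$$
$$R_j(F)=\{p\in M:F_i(p)=0\text{ for all }i\ne j\},$$
where $[\,\cdot\,,\cdot\,]$ denotes a line segment. These sets are closed and symmetric, and they contain $F^{-1}(0)\supset\Delta$.

A "sufficiently small" perturbation is one bounded by a suitable gauge. Applying (P) to $\operatorname{dist}(0,[F,G])$ on $M\setminus\operatorname{int}C$ gives the following stability property.

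**(S)** An inclusion $Z(F,G)\subset\operatorname{int}C$ persists under sufficiently small perturbations of $F$ and $G$.

A *matching* is a closed symmetric set $E$ with $\Delta\subset E\subset M$, such that for each $x\in Y$ there is at most one $y\ne x$ with $(x,y)\in E$.

**Lemma 2 (extension).** *Let $E$ be a matching, $\varphi:M\to\mathbb R$ a skew function, $\tau$ a gauge, and $N$ an open neighbourhood of $\Delta$. Let $V\subset Y\times\mathbb R$ be an open set containing $(x,t\varphi(x,y)/2)$ for all $(x,y)\in E$ and $t\in[0,1]$. Then there is a map $u:Y\to\mathbb R$, with graph in $V$, such that*
$$|\delta u-\varphi|<\tau\ \text{ on }E,\qquad u(x)=-u(y)\ \text{ for }(x,y)\in E\setminus N.$$

*Proof.* Replace $V$ by the open set of those $(x,r)$ for which the segment from $(x,0)$ to $(x,r)$ lies in $V$. The hypothesis still holds, and the fibres of $V$ are now intervals.

The set $E$ defines an equivalence relation on $Y$ whose classes have one or two points. Since $E$ is closed and $X$ is compact, saturations of closed sets are closed. Thus $Y\to Y/E$ is a closed map with finite fibres, and so $Y/E$ is metrizable.

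For a class $c=\{a,a'\}$ with $a\ne a'$, choose disjoint open neighbourhoods $U\ni a$ and $U'\ni a'$, and put $U_c=U\cup U'$. Let $u_c$ equal $\varphi(a,a')/2$ on $U$ and $-\varphi(a,a')/2$ on $U'$. For a one-point class, choose one neighbourhood $U_c=U$ and put $u_c=0$. By continuity, we can take the neighbourhoods so small that:

- the graph of $u_c$ lies in $V$;
- $|\delta u_c-\varphi|<\tau$ at every pair in $M$ with both points in $U_c$;
- every pair in $M$ with both points in $U$, or both in $U'$, belongs to $N$.

Shrink each $U_c$ to a saturated open neighbourhood of $c$. Pull back from $Y/E$ a locally finite partition of unity $(\psi_c)$ subordinate to this cover, and set $u=\sum\psi_cu_c$.

The graph of $u$ lies in $V$ because the fibres of $V$ are convex. If $(x,y)\in E$, then $\psi_c(x)=\psi_c(y)$ for all $c$. The other two conclusions therefore follow by averaging the corresponding properties of the $u_c$. ∎

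**Lemma 3 (changing one coordinate).** *Let $F,F'$ be skew maps that differ only in coordinate $j$, and let $G$ be isovariant. Let $O$ be a symmetric open set containing*
$$Z(F,G)\ \cup\ \{p\in R_j(F):F_j(p)F'_j(p)\le0\}.\tag{2}$$
*Then there is an isovariant map $G'$ with $Z(F',G')\subset O$. It is joined to $G$ by an isovariant homotopy whose values at each $p$ lie in the convex hull of $G(p),F(p),F'(p)$.*

*Proof.* The set (2) is the closed set $Z(F,G)\cup Z(F,F')$. Choose a symmetric map $\chi:M\to[0,2]$ equal to $0$ on this set and to $2$ outside $O$. Let $P_p:[0,2]\to\mathbb R^m$ run linearly from $G(p)$ to $F(p)$ on $[0,1]$, and then to $F'(p)$ on $[1,2]$. Put $G_t(p)=P_p(t\chi(p))$.

If $\chi(p)=0$, then $G_t(p)=G(p)$. Otherwise the whole path $P_p$ misses $0$. So every $G_t$ is isovariant. Outside $O$ we have $G_1=F'\ne0$, so $G'=G_1$ works. ∎

For $p,q\in\mathbb R^m$ and $1\le j\le m+1$, define the *staircase* $L^j(p,q)$ as follows. It is the broken line that starts at $p$ and changes the coordinates $i=j,j+1,\dots,m$, one after another, from $p_i$ to $(p_i+q_i)/2$. In particular $L^{m+1}(p,q)=L^j(p,p)=\{p\}$. Write $L^j_g(x,y)=L^j(g(x),g(y))$.

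**Lemma 4 (general position).** *Let $G$ be isovariant and $F$ skew, with $F_i=\delta g_i$ for $i$ in a given set $J\subset\{1,\dots,m\}$. After arbitrarily small perturbations of the $g_i$ $(i\in J)$, of the $F_i$ $(i\notin J)$, and of $G$, the last through a linear isovariant homotopy, the following hold.*

(a) *For every $j$, the set $Z(F,G)\cup R_j(F)$ is a matching.*

(b) *Suppose $J=\{1,\dots,m\}$, and put $Z=Z(\delta g,G)$. If $(x,x'),(y,y')\in Z$ and $(x,y)\notin Z$, then $L^1_g(x,x')\cap L^1_g(y,y')=\emptyset$.*

*Proof.* Let $\Sigma\subset\mathbb R^m\times\mathbb R^m$ consist of the pairs $(p,q)$ such that $0\in[p,q]$ or $p$ lies on a coordinate axis. This is a closed semialgebraic set of codimension $m-1$. Put $\Lambda(p)=L^1(0,-p)$, so that $L^1_g(x,x')=g(x)+\Lambda(\delta g(x,x'))$.

We shall exclude the following configurations of $r=3,3,4$ *distinct* points, respectively. The last two are considered only when $J=\{1,\dots,m\}$.

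1. $(F,G)(x,y)\in\Sigma$ and $(F,G)(x,z)\in\Sigma$.
2. $(F,G)(x,x')\in\Sigma$ and $F(y,x)\in\Lambda(F(x,x'))$.
3. $(F,G)(x,x')\in\Sigma$, $(F,G)(y,y')\in\Sigma$, and $F(y,x)\in\Lambda(F(x,x'))-\Lambda(F(y,y'))$.

Excluding the first gives (a). In (b), $Z$ is then an equivalence relation, so $\{x,x'\}$ and $\{y,y'\}$ are disjoint. If $x=x'$ and $y=y'$, the claim is that $g(x)\ne g(y)$, which follows from $(x,y)\notin Z$. The other cases follow by excluding the second and third configurations.

In each configuration, the values of $F$ and $G$ that occur define an evaluation map to $\mathbb R^{4m}$, $\mathbb R^{3m}$ or $\mathbb R^{5m}$. This map must avoid a closed semialgebraic set $\Gamma$ of codimension at least $2m-2$, $2m-2$ or $3m-4$, respectively. By (1) and $n\le m-2$, in each case
$$\operatorname{codim}\Gamma>rn+k.\tag{3}$$

Fix a gauge $\tau\le1$ and consider the perturbations
$$g_i+\tau w_i\ \ (i\in J),\qquad F_i+\tau v_i\ \ (i\notin J),\qquad G+\tau\min(1,|G|)\,H.$$
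Here $(w_i,v_i,H)$ ranges over the open unit ball of the Banach space of bounded continuous tuples with $v_i$ and $H$ skew. The change in $G$ is smaller than $|G|$ off $\Delta$, so the linear homotopy is isovariant.

The space of distinct $r$-tuples over $B$ is a countable union of compact boxes $T=A_1\times\dots\times A_r\times D$, where the $A_s\subset X$ are disjoint closed sets and $D\subset B$ is a cube. Avoiding $\Gamma$ on $T$ is an open condition on the perturbation. By Baire's theorem, it suffices to show that it is dense.

Start with any perturbation, and keep the notation $g_i,F_i,G$ for the perturbed maps. Consider the restrictions of the $g_i$ to the sets $A_s\times D$, and of the $F_i$ $(i\notin J)$ and $G$ to the sets $A_s\times A_t\times D$ with $s<t$. The weights $\tau$ and $\tau\min(1,|G|)$ are bounded away from zero on these sets. By Tietze's theorem and skew-symmetrization, every sufficiently small change of these restrictions comes from a small change of the perturbation. We make two such changes.

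First, take a fine finite open cover of $X$ whose nerve $\mathcal N$ has dimension at most $n$, and a subordinate partition of unity $(\psi_\alpha)$. Approximate the restrictions uniformly by expressions
$$\sum_\alpha\psi_\alpha(x)h_\alpha(b),\qquad \sum_{\alpha,\beta}\psi_\alpha(x)\psi_\beta(y)h_{\alpha\beta}(b),$$
with $h_\alpha$ and $h_{\alpha\beta}$ polynomial. The image of $T$ under evaluation now lies in a polynomial image $A$ of $\mathcal N^r\times D$. This is a semialgebraic set of dimension at most $rn+k$. By (3), the difference set $\Gamma-A$ has empty interior. So there are arbitrarily small translations that move $A$ off $\Gamma$.

Second, realize such a translation by adding small constants to the restrictions. This is possible also in the coordinates $i\in J$, because the pairs occurring in each configuration are the edges of a tree on its $r$ points. This proves density. ∎

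## 3. Proof of Theorem 1

Write $\mathcal U(g,\varepsilon)$ for the set of skew maps $H$ with $\|H-\delta g\|<2\varepsilon$. This set is closed under pointwise convex combinations with symmetric coefficients. Hence the homotopy of Lemma 3 stays in $\mathcal U(g,\varepsilon)$ whenever $F,F',G$ lie in it. Membership also persists under sufficiently small perturbations.

For the next three lemmas, fix a map $g^0$, a gauge $\varepsilon$, an isovariant map $G^0\in\mathcal U(g^0,\varepsilon)$, and a closed symmetric set $K\subset M$ disjoint from $\Delta$. Write $G\sim G^0$ if $G$ is joined to $G^0$ by an isovariant homotopy in $\mathcal U(g^0,\varepsilon)$. Call a pair $(g,G)$ *admissible* if $\|g-g^0\|<\varepsilon$ and $G\sim G^0$.

**Lemma 5.** *There are an admissible pair $(g,G)$ and a gauge $\eta$ such that*
$$\|g-g^0\|+\eta<\varepsilon,\qquad Z(\delta g,G)\subset\{|\delta g|<\eta\}\setminus K.$$
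*These properties persist under sufficiently small perturbations of the kind used in Lemma 4.*

*Proof.* Choose a gauge $\alpha<\varepsilon$ with $\|G^0-\delta g^0\|<2\alpha$, and put $\eta=\varepsilon-\alpha$. For $j=1,\dots,m+1$ in turn, we construct a skew map $F$ and a map $G\sim G^0$ such that:

- for $i<j$, $F_i=\delta g_i$ with $\|g_i-g^0_i\|<\alpha$;
- for $i\ge j$, $\|F_i-\delta g^0_i\|<2\alpha$;
- $Z(F,G)\subset\{|F|<\eta\}\setminus K$.

These conditions persist under small perturbations. For the last one, choose a closed neighbourhood $C$ of $Z(F,G)$ inside $\{|F|<\eta\}\setminus K$. Then apply (S), and apply (P) to $\eta-|F|$ on $C$.

For $j=1$ take $F=G=G^0$, so that $Z(F,G)=\Delta$.

Suppose stage $j\le m$ has been reached. By Lemma 4 we may assume that $E=Z(F,G)\cup R_j(F)$ is a matching. By (P) there is a gauge $\tau<\eta$ with
$$\tau<|F|\ \text{ on }K,\qquad \tau<\eta-|F|\ \text{ on }Z(F,G).$$
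Apply Lemma 2 with $\varphi=F_j-\delta g^0_j$, $N=M$ and $V=\{(x,r):|r|<\alpha\}$. Put $g_j=g^0_j+u$, and obtain $F'$ from $F$ by replacing $F_j$ with $\delta g_j$. Then $\|g_j-g^0_j\|<\alpha$, and $|F'-F|<\tau$ on $E$.

The open set $O=\{|F'|<\eta\}\setminus K$ contains $Z(F,G)$. If $p\in R_j(F)$ and $F_j(p)F'_j(p)\le0$, then both $|F(p)|$ and $|F'(p)|$ are less than $\tau$, so $p\in O$ as well. Lemma 3 gives $G'$ such that $(F',G')$ satisfies the conditions of stage $j+1$. Stage $m+1$ is the assertion. ∎

In the next lemma, the essential point is that $\rho$ is chosen before $\sigma$.

**Lemma 6 (pinching).** *There is a gauge $\rho$ such that, for every gauge $\sigma$, some admissible pair $(g,G)$ satisfies*
$$|\delta g|>\rho\ \text{ on }K,\qquad |\delta g|<\sigma\ \text{ on }Z(\delta g,G).$$

*Proof.* **Choice of $\rho$.** Take a pair $(g,G)$ from Lemma 5, perturbed to satisfy Lemma 4(b). The set
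$$S=\{(x,p)\in Y\times\mathbb R^m:\ p\in L^1_g(x,y)\text{ for some }(x,y)\in Z(\delta g,G)\}$$
is closed, because $X$ is compact. Its points satisfy $|p-g(x)|<\eta/2$, and hence $|p-g^0(x)|<\varepsilon$. Let $h$ be the distance to $S$ in $Y\times\mathbb R^m$.

Consider the set of $(x,y,p,q)$ with $(x,y)\in K$, $|p-g^0(x)|\le\varepsilon$ and $|q-g^0(y)|\le\varepsilon$. It is proper over $B$. On it, the function
$$|p-q|+h(x,p)+h(y,q)$$
is positive by Lemma 4(b). By (P), it exceeds $3\rho$ for some gauge $\rho$. Put
$$W=\{(x,p):h(x,p)<\rho,\ |p-g^0(x)|<\varepsilon\},$$
and let $W_x\subset\mathbb R^m$ be the fibre of $W$ over $x\in Y$. Then $W$ is an open neighbourhood of $S$. Moreover, for every map $g'$,
$$g'(x)\in W_x\text{ for all }x\quad\Longrightarrow\quad\|g'-g^0\|<\varepsilon\ \text{ and }\ |\delta g'|>\rho\text{ on }K.\tag{4}$$
From now on $W$ and $\rho$ are fixed, while $(g,G)$ will change.

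**The inductive condition.** Let $\sigma$ be given. Let $O_j(g)$ be the symmetric open set of pairs $(x,y)\in M$ such that
$$|\delta g_i(x,y)|<\sigma\ \text{ for }i<j,\qquad L^j_g(x,y)\subset W_x,\qquad L^j_g(y,x)\subset W_y.$$
For $j=1,\dots,m+1$ we construct an admissible pair with
$$Z(\delta g,G)\subset O_j(g).\tag{5}$$
The pair above works for $j=1$. The case $j=m+1$ proves the lemma: on the diagonal, (5) says that $g(x)\in W_x$, so (4) applies.

Let $C$ be any closed symmetric neighbourhood of $Z(\delta g,G)$ inside $O_j(g)$. Apply (P) to the distance from $\{x\}\times L^j_g(x,y)$ to the complement of $W$. This gives a gauge $\gamma$ such that
$$\text{for }(x,y)\in C,\text{ the closed }\gamma\text{-neighbourhood of }L^j_g(x,y)\text{ lies in }W_x.\tag{6}$$
Similarly, $\sigma-|\delta g_i|$ is bounded below on $C$ by a gauge for $i<j$. Together with (S), this shows that (5) persists under small perturbations.

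**The inductive step.** Suppose (5) holds for some $j\le m$. By Lemma 4 we may assume that $E=Z\cup R_j(\delta g)$ is a matching, where $Z=Z(\delta g,G)$. Choose $C$ and $\gamma$ as above for this perturbed pair.

Choose a symmetric map $\chi:M\to[0,1]$ equal to $1$ on $Z$ and to $0$ outside $\operatorname{int}C$. Choose a gauge $\tau<\min(\gamma,\sigma)$ with $\tau<|\delta g|$ outside $\operatorname{int}C$. Let $e_j$ be the $j$-th coordinate vector. Apply Lemma 2 with
$$\varphi=-\chi\,\delta g_j,\qquad N=\{|\delta g|<\gamma\},$$
$$V=\{(x,r):\text{the closed }\gamma\text{-ball about }g(x)+re_j\text{ lies in }W_x\}.$$
The hypothesis on $V$ follows from (6). Indeed, if $(x,y)\in C$, the point $g(x)+\frac t2\varphi(x,y)e_j$ lies on the first edge of $L^j_g(x,y)$. If $(x,y)\notin C$, then $\varphi(x,y)=0$, and we apply (6) to $(x,x)$.

Put $g'=g+ue_j$. Then $g'(x)\in W_x$ for all $x$, and
$$|\delta g'_j-(1-\chi)\delta g_j|<\tau\quad\text{on }E.\tag{7}$$

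We now check the hypothesis of Lemma 3 for $F=\delta g$, $F'=\delta g'$ and $O=O_{j+1}(g')$. Let $(x,y)$ lie in $Z$, or lie in $R_j(\delta g)$ and satisfy $\delta g_j\,\delta g'_j\le0$. In either case the two terms in (7) have nonpositive product. So at $(x,y)$ we have
$$|\delta g'_j|<\tau,\qquad (1-\chi)|\delta g_j|<\tau.$$
It follows that $(x,y)\in C$. Otherwise we would have $(x,y)\in R_j(\delta g)$ and $\chi(x,y)=0$, giving $|\delta g|=|\delta g_j|<\tau$, contrary to the choice of $\tau$. Therefore $|\delta g'_i(x,y)|<\sigma$ for all $i\le j$.

It remains to check the staircase condition. There are two cases.

- If $(x,y)\in N$, then $L^{j+1}_{g'}(x,y)$ lies within $\gamma$ of $g'(x)$. So it lies in $W_x$, by the definition of $V$.
- If $(x,y)\notin N$, then $u(x)=-u(y)$, and hence
$$g'_j(x)=\tfrac12\big(g_j(x)+g_j(y)\big)+\tfrac12\,\delta g'_j(x,y).$$
Thus $L^{j+1}_{g'}(x,y)$ is the part of $L^j_g(x,y)$ after its first edge, translated by $\frac12\delta g'_j(x,y)e_j$. This vector has length less than $\gamma$, so the staircase lies in $W_x$ by (6).

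The same argument applies to $(y,x)$, so $(x,y)\in O_{j+1}(g')$. Lemma 3 now gives $G'$ with $Z(\delta g',G')\subset O_{j+1}(g')$. The pair $(g',G')$ is admissible, by (4) and the convex hull property in Lemma 3. ∎

**Lemma 7.** *There are a map $g^1$, an isovariant map $G^1\sim G^0$, and a gauge $\varepsilon_1<\varepsilon/2$ such that*
$$\|g^1-g^0\|+\varepsilon_1<\varepsilon,\qquad \|G^1-\delta g^1\|<2\varepsilon_1,\qquad |\delta g^1|>2\varepsilon_1\ \text{ on }K.$$

*Proof.* Choose a gauge $\varepsilon'<\varepsilon$ with $G^0\in\mathcal U(g^0,\varepsilon')$. Apply Lemma 6, with $\varepsilon'$ in place of $\varepsilon$, to obtain $\rho$. Choose
$$\varepsilon_1<\min(\varepsilon/2,\ \varepsilon-\varepsilon',\ \rho/2),$$
and let $(g^1,G)$ be the pair given by that lemma for $\sigma=\varepsilon_1$. The first and third inequalities then hold.

Choose a symmetric map $\chi:M\to[0,1]$ equal to $1$ on $Z=Z(\delta g^1,G)$ and to $0$ outside $\{|\delta g^1|<\varepsilon_1\}$. Choose a gauge $c$ with $c\|G\|<\varepsilon_1$, and put
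$$G^1=(1-\chi)\,\delta g^1+\chi c\,G.$$
Then $|G^1-\delta g^1|=\chi\,|cG-\delta g^1|<2\varepsilon_1$.

Consider the linear homotopy from $G$ to $G^1$. On $Z$ its values are positive multiples of $G$. Off $Z$ they are positive multiples of points of $[G,\delta g^1]$, so they are nonzero. The homotopy is therefore isovariant. It lies in $\mathcal U(g^0,\varepsilon)$ because both of its ends do. ∎

*Proof of Theorem 1.* Start with $(g^0,G^0,\varepsilon_0)=(g,G,\varepsilon)$. Apply Lemma 7 repeatedly, using $K_i=\{(x,y):d(x,y)\ge1/i\}$ at the $i$-th step. We obtain $g^i,G^i,\varepsilon_i$ with
$$\varepsilon_i\le2^{-i}\varepsilon,\qquad \|g^{i+1}-g^i\|<\varepsilon_i-\varepsilon_{i+1},\qquad |\delta g^i|>2\varepsilon_i\ \text{ on }K_i\ \ (i\ge1).$$
The $g^i$ converge locally uniformly to a map $f$, and $\|f-g^i\|<\varepsilon_i$ for all $i\ge0$. So $\delta f$ has no zero on any $K_i$. Hence $f$ is fibrewise injective.

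The sets $\mathcal U(g^i,\varepsilon_i)$ are nested and contain $\delta f$. The isovariant homotopy from $G^i$ to $G^{i+1}$ lies in $\mathcal U(g^i,\varepsilon_i)$, so it stays within $4\varepsilon_i$ of $\delta f$. Run it during the time interval $[1-2^{-i},1-2^{-i-1}]$, and take $\delta f$ at time $1$. This is the required homotopy. ∎

## 4. Proofs of Theorems A and B

*Proof of Theorem B.* If $f$ is an embedding, then $\delta f$ is isovariant and $\|\delta f-\delta g\|\le2\|f-g\|$. This gives the inequality $\ge$. Theorem 1 with $k=0$ gives the inequality $\le$. (The distance to the empty set is $\infty$.) ∎

*Proof of Theorem A.* The normalization $G\mapsto G/|G|$ is a homotopy equivalence $\operatorname{Iso}(X,m)\to\operatorname{Eq}(X,m)$. Indeed, a right inverse sends $\Phi$ to $d(x,y)\Phi(x,y)$, extended by zero on $\Delta$. This assignment is continuous because $d$ is uniformly small outside a large compact subset of $\tilde X$. The other composite is linearly homotopic to the identity.

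It therefore suffices to prove that $\delta:\operatorname{Emb}(X,m)\to\operatorname{Iso}(X,m)$ is $(2m-3n-3)$-connected. Let $0\le k\le2m-3n-3$, and let $D^k$ be the closed unit ball in $\mathbb R^k$. Suppose we are given maps
$$G:D^k\to\operatorname{Iso}(X,m),\qquad g:\partial D^k\to\operatorname{Emb}(X,m)$$
with $\delta g=G$ on $\partial D^k$. We must extend $g$ to a map $f:D^k\to\operatorname{Emb}(X,m)$ with $\delta f\simeq G$ rel $\partial D^k$.

Extend $g$ to any family of maps $X\to\mathbb R^m$ over $D^k$. On $\operatorname{int}D^k\cong\mathbb R^k$ define the gauge
$$\varepsilon(b)=\|G_b-\delta g_b\|+1-|b|.$$
Theorem 1 gives a family $f$ and a homotopy $G_t$ over the interior. Since $\varepsilon$ tends to $0$ at $\partial D^k$, the family $f$ extends continuously by $g$, and $G_t$ extends by the stationary homotopy. ∎

The van Kampen obstruction $\vartheta(X)\in\check H^{2n}(\tilde X/\mathbb Z_2;\mathbb Z)$ of [MS] is the Euler class of the orientable vector bundle $\tilde X\times_{\mathbb Z_2}\mathbb R^{2n}$.

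**Corollary 8.** *For every $n\ge3$, an $n$-dimensional compactum $X$ embeds in $\mathbb R^{2n}$ if and only if $\vartheta(X)=0$.*

*Proof.* Equivariant maps $\tilde X\to S^{2n-1}$ are the sections of the sphere bundle of this vector bundle. The base is separable metrizable of dimension at most $2n$. By ordinary obstruction theory, applied to nerves of dimension at most $2n$, a section exists exactly when the Euler class vanishes. Since $4n\ge3n+3$, Theorem A applies. ∎

The case $n>3$ is [MS, Theorem 2.2]. The case $n=3$ answers [MS, Problem 2.5].

## 5. Proof of Theorem C

Fix $n\ge2$ and put $r=n-1\ge1$. Homology is singular, with integer coefficients.

### The space

Let $P$ be the join of $n$ three-point sets; for $n=2$ this is the graph $K_{3,3}$. It is a connected $r$-dimensional complex, homotopy equivalent to a wedge of $r$-spheres.

Take three disjoint copies $P_0,P_1,P_2$ of $P$. Join $P_0$ to $P_1$ by an arc, and $P_1$ to $P_2$ by another arc. Call the resulting $r$-polyhedron $Q$. Let $Q'$ be the union of $P_1$, $P_2$ and the second arc. Note that $Q'$ is disjoint from $P_0$.

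For $\xi\in H_r(P)$, let $\xi_a$ denote its copy in $H_r(P_a)$. Both $P_1$ and $Q'$ are homotopy equivalent to wedges of $r$-spheres, so every homomorphism $H_r(P_1)\to H_r(Q')$ is induced by a PL map. Choose a PL map $\alpha:P_1\to Q'$ with
$$\alpha_*\xi_1=3\xi_1+\xi_2\qquad\text{for all }\xi\in H_r(P).$$

Define PL maps $f_i:Q\to Q$ for $i\ge0$ as follows.

- For even $i$, the map $f_i$ is the identity on $P_0\cup P_2$ and equals $\alpha$ on $P_1$.
- For odd $i$, the map $f_i$ is the identity on $P_0\cup P_1$ and maps $P_2$ onto $P_0$ by the identification of copies.

In both cases, extend over the two arcs by PL paths in the connected polyhedron $Q$.

Form the mapping telescope from the cylinders $Q\times[i,i+1]$, gluing $(q,i+1)$ in the $i$-th cylinder to $(f_i(q),i+1)$ in the next. Let $X$ be its one-point compactification, with added point $\infty$. The second coordinate gives a level function $X\to[0,\infty]$.

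Following the cylinder lines gives level-preserving maps $h_i:Q\times[i,\infty]\to X$. They are determined by
$$h_i(q,s)=(q,s)\quad(i\le s<i+1),\qquad h_i(q,s)=h_{i+1}(f_i(q),s)\quad(s\ge i+1),$$
and $h_i(q,\infty)=\infty$.

The space $X$ is a compactum, and it has dimension $n$ by the countable sum theorem. The telescope $X\setminus\{\infty\}$ is a locally finite union of mapping cylinders of PL maps, so it is locally contractible. The homotopy
$$h_i(q,s)\mapsto h_i(q,s+t),\qquad t\in[0,\infty],$$
contracts $X$ to $\infty$. It also contracts each neighbourhood $\{\text{level}\ge s\}$ of $\infty$ within itself. So $X$ is a finite-dimensional, contractible, locally contractible compactum. Hence it is an AR [Bo, Chapter V].

Suppose, for a contradiction, that there is an equivariant map $\Phi:\tilde X\to S^{2n-1}$.

### Linking homomorphisms

For $U\subset Q^2$, let $E(U)$ be the double mapping cylinder of the two projections $Q\leftarrow U\to Q$. It is obtained from $U\times[-\infty,\infty]$ by attaching $(x,y,-\infty)$ to $x$ in one copy of $Q$, and $(x,y,+\infty)$ to $y$ in another. Since $\dim Q=r<2r$, the Mayer–Vietoris sequence gives a natural isomorphism
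$$H_{2r}(U)\cong H_{2r+1}(E(U))=H_{2n-1}(E(U)).\tag{8}$$

Write $t_\pm=\max(\pm t,0)$. For $i\le s\le i+1$ put
$$\theta_{i,s}(x,y,t)=\big(h_i(x,s+t_+),\ h_i(y,s+t_-)\big).$$
At $t=-\infty$ this depends only on $x$, and at $t=+\infty$ only on $y$. So it defines a map $E(U)\to X^2$.

For $t\ne0$ the two points have different levels, and so they are distinct. It follows that $\theta_{i,i}$ maps $E(\tilde Q)$ into $\tilde X$. Using (8), the map $\Phi\circ\theta_{i,i}$ induces a homomorphism
$$\lambda_i:H_{2r}(\tilde Q)\to H_{2n-1}(S^{2n-1})=\mathbb Z.$$

**Lemma 9.** *Let $U\subset\tilde Q$, and suppose that $f_i(x)\ne f_i(y)$ for all $(x,y)\in U$. Then for every $w\in H_{2r}(U)$,*
$$\lambda_i(w)=\lambda_{i+1}\big((f_i\times f_i)_*w\big).$$

*Proof.* By the hypothesis, $\theta_{i,s}$ maps $E(U)$ into $\tilde X$ for all $s\in[i,i+1]$. At $s=i+1$ it is the composite of $\theta_{i+1,i+1}$ with the map $E(U)\to E(\tilde Q)$ induced by $f_i$. The lemma follows from homotopy invariance and the naturality of (8). ∎

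### An odd class

Let $D\subset\tilde P$ be the union of all products of two disjoint simplices of $P$. The double mapping cylinder of $P\leftarrow D\to P$ is the simplicial deleted join of $P$. Its involution is $(x,y,t)\mapsto(y,x,-t)$.

The deleted join of a three-point set is a hexagon with the antipodal involution, and deleted joins commute with joins. So the deleted join of $P$ is $S^{2n-1}$ with the antipodal involution. This is the classical Flores construction; see [Ma, Chapter 5]. By (8) for $P$, the fundamental class of this sphere corresponds to a generator $z\in H_{2r}(D)$.

For $a=0,1,2$, let $D_a\subset P_0\times P_a$ be the copy of $D$. Each $D_a$ lies in $\tilde Q$. Let $z_a\in H_{2r}(\tilde Q)$ be the class of the copy of $z$ in $D_a$.

The restriction of $\Phi\circ\theta_{0,0}$ to the deleted join of $P_0$ is an antipode-preserving map $S^{2n-1}\to S^{2n-1}$. By Borsuk's theorem it has odd degree. Hence
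$$\lambda_0(z_0)\ \text{ is odd}.\tag{9}$$

### The contradiction

Let $i$ be even. The map $f_i\times f_i$ is the identity on $D_0$, and it sends $P_0\times P_1$ into $P_0\times Q'\subset\tilde Q$. By the Künneth formula, the image of $z$ in $H_{2r}(P\times P)$ is a sum of cross products of classes in $H_r(P)$. The formula for $\alpha_*$ therefore shows that $z_1$ is sent to $3z_1+z_2$. Lemma 9 gives
$$\lambda_i(z_0)=\lambda_{i+1}(z_0),\qquad \lambda_i(z_1)=\lambda_{i+1}(3z_1+z_2).$$

Let $i$ be odd. The map $f_i\times f_i$ is the identity on $D_0$ and on $D_1$, and it identifies $D_2$ with $D_0\subset\tilde Q$. Lemma 9 gives
$$\lambda_i(z_0)=\lambda_{i+1}(z_0),\qquad\lambda_i(z_1)=\lambda_{i+1}(z_1),\qquad\lambda_i(z_2)=\lambda_{i+1}(z_0).$$

Now put $N_l=\lambda_{2l}(z_0+2z_1)\in\mathbb Z$. Combining the two steps,
$$N_l=\lambda_{2l+1}(z_0+6z_1+2z_2)=\lambda_{2l+2}(3z_0+6z_1)=3N_{l+1}.$$
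So $N_0$ is divisible by every power of $3$, and therefore $N_0=0$. But $N_0$ is odd by (9). This contradiction shows that $\Phi$ does not exist, and proves Theorem C. ∎
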